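# A GROWTH GAP FOR GROUPS OF BOUNDED EXPONENT AND FOR ENGEL GROUPS

Claude

*Autonomous unpublished manuscript*

We show that in every infinite finitely generated group of exponent $m$, the ball of radius $n$ has at least $\exp(cn^{1/(100m)})$ elements. A similar bound holds in every finitely generated $r$-Engel group that is not nilpotent. This proves the weak form of Grigorchuk's gap conjecture in each Burnside variety and each Engel variety. The bounds hold at all radii, with constants depending only on the law and the number of generators. They follow from a lower bound for the entropy of a random walk.

**1. Introduction.** Let $\Gamma$ be a group generated by $k$ elements, and let $V(n)$ be the number of elements that are products of at most $n$ generators and their inverses. We put $[x,y]=x^{-1}y^{-1}xy$ and
$$e_0(x,y)=x,\qquad e_{j+1}(x,y)=[e_j(x,y),y].$$
A group has *exponent $m$* if it satisfies the law $x^m=1$, and it is *$r$-Engel* if it satisfies the law $e_r(x,y)=1$. Throughout, $k,m,r\ge2$. We will prove, for groups satisfying one of these laws, bounds of the form
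$$V(n)\ge \exp(cn^\gamma),\qquad n\ge1. \tag{1.1}$$

By Gromov's theorem [10], a group of polynomial growth is virtually nilpotent. Grigorchuk's gap conjecture asserts the same for groups whose growth is strictly smaller than $e^{\sqrt n}$. Its weak form allows any positive power of $n$ in place of $\sqrt n$; see [9]. The conjecture was proved for residually finite $p$-groups by Grigorchuk [8] and for residually nilpotent groups by Lubotzky and Mann [13]. Wilson [19] proved the weak form for residually soluble groups. For an arbitrary group that is not virtually nilpotent, Shalom and Tao [17] obtained the lower bound $n^{c(\log\log n)^c}$.

The methods of [8, 13, 19] need many finite quotients. An infinite finitely generated group of bounded exponent has only finitely many, by Zelmanov's solution of the restricted Burnside problem [21, 22]. Likewise, a finitely generated $r$-Engel group that is not nilpotent is never residually finite [18]. Adian [1] showed that free Burnside groups of large odd exponent grow exponentially, but this gives no information on their infinite quotients. To our knowledge, no bound of the form (1.1) was known for a general group in either class.

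THEOREM 1.2 (Bounded exponent). *There is $c=c(k,m)>0$ such that every infinite $k$-generated group of exponent $m$ satisfies* (1.1) *with $\gamma=1/(100m)$.*

THEOREM 1.3 (Engel groups). *There is $c=c(k,r)>0$ such that every $k$-generated $r$-Engel group that is not nilpotent satisfies* (1.1) *with $\gamma=8^{-r-2}$.*

Thus the failure of (1.1) at a single radius forces the group to be finite or nilpotent, respectively. Gaps for Følner sets and return probabilities follow.

COROLLARY 1.4. *Let $\Gamma$, $c$ and $\gamma$ be as in either theorem.*

(i) *If $A\subset\Gamma$ is finite and $|aA\setminus A|<|A|/(2n)$ for each generator $a$, then $|A|\ge\frac12\exp(cn^\gamma)$.*

(ii) *The return probability of simple random walk on $\Gamma$ at time $n$ is at most $C\exp(-c'n^{\gamma/(\gamma+2)})$, for some $C,c'>0$.*

REMARK 1.5. Our exponents depend on the law and are well below $1/2$. We prove neither the original conjecture for these classes nor its weak form for arbitrary groups. Theorem 1.3 is a dichotomy and does not decide for which $r$ nonnilpotent examples exist.

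We will reduce both theorems to groups of the following kind.

CONDITION 1.6. *The group $G$ is finitely generated and has no nontrivial finite quotient. Either $G$ has exponent $m$, in which case we put $\beta=10m+6$, or $G$ is $r$-Engel, in which case we put $\beta=5\cdot8^r$.*

Fix a finite symmetric generating set $S$ of $G$ containing $1$. Write $B_n=S^n$ and let $|g|$ be the word length. The operator norm is denoted by $\|\cdot\|$ and the Hilbert–Schmidt norm by $\|\cdot\|_2$. All projections are orthogonal. The main step says that a subspace which is almost invariant, with an error polynomially small in its dimension, is almost fixed pointwise.

THEOREM 1.7 (Almost invariant subspaces). *Assume Condition* 1.6. *There is $D_0$ such that the following holds for all integers $D\ge D_0$. If $\pi$ is a unitary representation of $G$ and $Q$ is a projection of rank at most $D$ with*
$$\|\pi(s)Q-Q\pi(s)\|_2\le D^{-\beta},\qquad s\in S, \tag{1.8}$$
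*then $\|\pi(s)Q-Q\|\le D^{-2}$ for all $s\in S$.*

Let $\mu$ be a symmetric probability measure with support $S$ and $\mu(1)\ge1/2$. We write $\operatorname{Ent}$ for Shannon entropy.

THEOREM 1.9 (Entropy bound). *Assume Condition* 1.6. *There is $c>0$ such that, for every nontrivial quotient $H$ of $G$, the image $p_t$ of $\mu^{*t}$ in $H$ satisfies*
$$\operatorname{Ent}(p_t)\ge c\,t^{1/(6\beta+12)},\qquad t\ge1.$$

A few words about the proofs. The passage from cocycles to entropy is a quantitative version of Ozawa's proof of Gromov's theorem [16]. It uses an entropy inequality of the kind found in [2, 5]. Cocycles built from approximate eigenvectors were used by Lee and Peres [12].

What we add is Theorem 1.7. The law forces certain traces to lie close to algebraic integers. After rounding, these traces form a matrix that is close to one of small rank, and integrality makes its large minors vanish. This resembles the classical use of Hankel determinants to prove that a power series with integer coefficients is rational. The standard realization of a Hankel matrix (cf. [7]) then produces a linear group. A dimension count, related to the escape from subvarieties in [6], shows that this group satisfies the law, and we deduce that it is trivial.

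Section 2 contains this algebraic argument. Theorem 1.7 is proved for bounded exponent in Section 3 and for Engel groups in Section 4. The entropy bound is obtained in Section 5 and the growth bounds in Section 6.

**2. Some preliminary results.** We use the following four theorems.

(a) A subgroup of $GL_q(\mathbb C)$ of finite exponent is finite (Burnside [3]).

(b) For given $k$ and $m$, there are only finitely many finite $k$-generated groups of exponent $m$ (Zelmanov [21, 22]). For general $m$ this relies on the Hall–Higman reduction and the classification of finite simple groups.

(c) A finitely generated subgroup of $GL_q(\mathbb C)$ is residually finite (Mal'cev [14]).

(d) A finitely generated residually finite $r$-Engel group is nilpotent (Wilson [18]).

Until the end of Section 5 we assume Condition 1.6. The constants $C,c>0$, and the meaning of "$D$ is large," depend only on $G$, $S$, $\mu$ and the law. We write the law as $w=1$, where $w$ is $x^m$ or $e_r(x,y)$. The length of $w$ without cancellation is $\ell=m$ or $\ell=3\cdot2^r-2$, respectively.

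A nontrivial finitely generated abelian group has a nontrivial finite quotient, so $G$ is perfect. For each $s\in S$ we may therefore fix a word $v_s$ in the letters of $S$ which represents $s$ and in which every letter has exponent sum zero.

LEMMA 2.1. *Let $A$ be a bounded operator with an orthonormal basis of eigenvectors. Let $E$ be its spectral projection for a set of eigenvalues at distance at least $\theta>0$ from the remaining ones. Then, for every bounded $B$,*
$$\|BE-EB\|_2\le\theta^{-1}\|BA-AB\|_2.$$

PROOF. In the basis of eigenvectors, with eigenvalues $a_i$, the entries of $BA-AB$ are $B_{ij}(a_j-a_i)$. The corresponding entry of $BE-EB$ is $\pm B_{ij}$ if exactly one of $a_i,a_j$ belongs to the set, and is $0$ otherwise. □

LEMMA 2.2. *Let $E,E'$ be projections, with $E$ of finite rank $d$. Then $\operatorname{tr}(EE')$ is within $2\|EE'-E'E\|_2^2$ of an integer in $[0,d]$.*

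PROOF. Let $x_1,\dots,x_d\in[0,1]$ be the eigenvalues of $EE'E$ on the range of $E$. Then
$$\sum_i x_i(1-x_i)=\|(1-E)E'E\|_2^2\le\|EE'-E'E\|_2^2.$$
Now use $\min(x,1-x)\le2x(1-x)$. □

LEMMA 2.3. *Let $K\subset\mathbb C$ be a number field of degree at most $\nu$, and let $N,D\ge1$ be integers. Let $M$ be a matrix of algebraic integers in $K$, all of whose conjugates have modulus at most $D$. Suppose that $M$ is entrywise within $\delta<(2ND)^{-2\nu}$ of a complex matrix of rank at most $N$. Then $\operatorname{rank}M<2N$.*

PROOF. Let $M'$ be a $2N\times2N$ submatrix. All its singular values are at most $2ND$, and the $N$ smallest are at most $2N\delta$. Hence
$$|\det M'|\le(2ND)^{2N}\delta^N.$$
Under each of the other embeddings of $K$, the determinant has modulus at most $(2ND)^{2N}$. Its norm is therefore a rational integer of modulus at most $((2ND)^{2\nu}\delta)^N<1$. So $\det M'=0$. □

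DEFINITION 2.4. A map $\sigma$ from $B_L$ to a group is a *local homomorphism* if $\sigma(gh)=\sigma(g)\sigma(h)$ whenever $g,h,gh\in B_L$.

LEMMA 2.5. *There is $L_0\ge1$ with the following property. If $\sigma:B_{L_0}\to GL_q(\mathbb C)$ is a local homomorphism, for any $q$, and the group $\Lambda$ generated by $\sigma(S)$ satisfies the law $w=1$, then $\Lambda$ is trivial.*

PROOF. Suppose that $w=x^m$. By (a) and (b), there are only finitely many possibilities for the abstract group $\Lambda$ together with the map $S\to\Lambda$. When $\Lambda$ is nontrivial, this map does not extend to a homomorphism of $G$, so it violates some relation $s_1\cdots s_n=1$ of $G$. Choose one such relation for each possibility, and take $L_0$ larger than all their lengths.

In the Engel case, take $L_0$ larger than the lengths of the words $v_s$. Then $\Lambda$ is perfect. It is nilpotent by (c) and (d), and hence trivial. □

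The next proposition will be applied in both cases.

PROPOSITION 2.6. *Let $K,\nu,N,D$ be as in Lemma* 2.3, *and let $L$ be an integer with*
$$L\ge\max\{L_0,\ \ell(8N^2)^\ell\}.$$
*Let $f$ be a function on $B_{4NL}$ whose values are algebraic integers in $K$, with all conjugates of modulus at most $D$. Suppose that the matrix $(f(xy))_{x,y\in B_{2NL}}$ is entrywise within $\delta<(2ND)^{-2\nu}$ of a matrix of rank at most $N$. Then $f$ is constant on $B_L$.*

PROOF. By Lemma 2.3, the ranks of the matrices $(f(xy))_{x,y\in B_{iL}}$, $0\le i\le2N$, are all less than $2N$. They are nondecreasing in $i$, so two consecutive ones are equal. Thus there is $a$, with $a+L\le2NL$, such that the matrices on $B_a$ and on $B_{a+L}$ have the same rank $q<2N$. If $q=0$, then $f=0$ on $B_L$. We assume that $q\ge1$.

For $y\in B_{a+L}$, define the function $f_y$ on $B_{a+L}$ by $f_y(x)=f(xy)$. Let $W$ be the span of these functions, so that $\dim W=q$. By the equality of ranks, $W$ is spanned by the $f_y$ with $y\in B_a$, and restriction to $B_a$ is injective on $W$.

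For $g\in B_L$ and $\phi\in W$, let $\sigma(g)\phi$ be the element of $W$ such that
$$(\sigma(g)\phi)(x)=\phi(xg),\qquad x\in B_a.$$
This element is unique. It exists because, for $\phi=f_y$ with $y\in B_a$, we can take $f_{gy}$. The map $\sigma(g)$ is linear, $\sigma(1)$ is the identity, and comparison of restrictions gives
$$\sigma(g)f_y=f_{gy}\qquad\text{whenever } y,gy\in B_{a+L}. \tag{2.7}$$
If $g,h,gh\in B_L$ and $y\in B_a$, then (2.7) yields $\sigma(g)\sigma(h)f_y=f_{ghy}=\sigma(gh)f_y$. Hence $\sigma:B_L\to GL(W)$ is a local homomorphism. Let $\Lambda$ be the group generated by $\sigma(S)$, regarded as a group of matrices.

We show that $\Lambda$ satisfies the law. Put $n=(8N^2)^\ell$. Since $\ell n\le L$, we have $w(X,Y)=1$ for $X,Y\in\sigma(S)^n$. Consider the representation
$$\Phi(X)=\bigl(1\oplus X\oplus(X^{-1})^{\mathsf T}\bigr)^{\otimes\ell},\qquad X\in\Lambda.$$
Its image spans a space of dimension at most $(1+2q^2)^\ell\le n$. The spans of the sets $\Phi(\sigma(S)^i)$ increase with $i$, and once two consecutive ones agree they remain constant. Thus $\Phi(\sigma(S)^n)$ and $\Phi(\Lambda)$ have the same span.

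For fixed $Y$, each entry of $w(X,Y)-1$ is a polynomial of degree at most $\ell$ in the entries of $X$ and $X^{-1}$, and so is a linear function of $\Phi(X)$. It follows that $w(X,Y)=1$ for $X\in\Lambda$ and $Y\in\sigma(S)^n$. The same argument in the second variable gives the law on all of $\Lambda$.

By Lemma 2.5, $\Lambda$ is trivial. For $g\in B_L$, we conclude from (2.7) that $f(g)=(\sigma(g)f_1)(1)=f(1)$. □

We fix some notation for the proof of Theorem 1.7. Let $\varepsilon=D^{-\beta}$ and $d=\operatorname{rank}Q$. We may assume that $d\ge1$. Let $\rho(g)=Q\pi(g)Q$, acting on the range of $Q$. From (1.8) and the identity $\rho(gh)-\rho(g)\rho(h)=Q\pi(g)(1-Q)\pi(h)Q$, we get
$$\|\pi(g)Q-Q\pi(g)\|_2\le|g|\varepsilon,\qquad \|\rho(gh)-\rho(g)\rho(h)\|\le|h|\varepsilon. \tag{2.8}$$

**3. The bounded exponent case.** Here the function to be rounded is the trace of $\rho$.

PROOF OF THEOREM 1.7 FOR EXPONENT $m$. Put
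$$N=D^2,\qquad L=m(8N^2)^m,\qquad R=4NL.$$
For large $D$ we have $L\ge L_0$ and $R\le D^{4m+3}$, so that
$$R\varepsilon\le D^{-6m-3}. \tag{3.1}$$
Let $\zeta=e^{2\pi i/m}$ and $g\in B_R$. Since $g^m=1$, the spectral decomposition of $\pi(g)$ is
$$\pi(g)=\sum_{j=0}^{m-1}\zeta^jE_j,\qquad E_j=\frac1m\sum_{i=0}^{m-1}\zeta^{-ij}\pi(g^i).$$
By (2.8), $\|E_jQ-QE_j\|_2\le mR\varepsilon$. Lemma 2.2 provides an integer $n_j(g)\ge0$ within $2(mR\varepsilon)^2$ of $\operatorname{tr}(QE_j)$. For large $D$, the sum of these $m$ errors is at most $R\varepsilon<1$. Consequently $\sum_jn_j(g)=d$, and the function
$$\chi(g)=\sum_jn_j(g)\zeta^j$$
satisfies
$$|\chi(g)-\operatorname{tr}\rho(g)|\le R\varepsilon,\qquad \chi(1)=d. \tag{3.2}$$
Its values are algebraic integers in $\mathbb Q(\zeta)$, a field of degree at most $m$. All their conjugates have modulus at most $d\le D$.

For $x,y\in B_{2NL}$ and large $D$, it follows from (2.8), (3.1) and (3.2) that
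$$|\chi(xy)-\operatorname{tr}(\rho(x)\rho(y))|\le2DR\varepsilon<(2ND)^{-2m}.$$
The matrix $(\operatorname{tr}(\rho(x)\rho(y)))$ has rank at most $d^2\le N$. By Proposition 2.6, $\chi(s)=d$ for all $s\in S$. Therefore
$$\|\pi(s)Q-Q\|_2^2=2d-2\operatorname{Re}\operatorname{tr}\rho(s)\le2R\varepsilon\le D^{-4}.\qquad\square$$

**4. The Engel case.** The integers will now be traces of products of two almost commuting projections. We use them to lower the Engel degree one step at a time.

PROOF OF THEOREM 1.7 FOR $r$-ENGEL GROUPS. Put $N=D^{2^r}$ and $a=3\cdot2^r$. For $1\le j\le r$, let
$$L_j=(4N)^{j-1}\ell(8N^2)^\ell,\qquad \delta_j=D^{-a4^j}.$$
Then $L_r\le CD^{7\cdot4^r}$ and $\delta_r=D^{-3\cdot8^r}$. Since $r\ge2$ and $\varepsilon=D^{-5\cdot8^r}$, for large $D$ we have
$$L_1\ge L_0,\qquad L_r\varepsilon\le D^{-3}\delta_r,\qquad D^{-a}<(2ND)^{-2}. \tag{4.1}$$

Let $U(g)$ be a unitary factor in the polar decomposition of the contraction $\rho(g)$. Since $\rho(g)^*=\rho(g^{-1})$, (2.8) gives
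$$\|U(g)-\rho(g)\|\le\|1-\rho(g)^*\rho(g)\|\le|g|\varepsilon.$$
Hence
$$U(1)=1,\qquad \|U(gh)-U(g)U(h)\|\le3(|g|+|h|)\varepsilon. \tag{4.2}$$

Fix $y\in S$, and put $Y=U(y)$ and $Z_j(x)=e_j(U(x),Y)$. We prove by descending induction that, for $1\le j\le r$,
$$\|Z_j(x)-1\|\le\delta_j,\qquad x\in B_{L_j}. \tag{4.3}$$
For $j=r$, the Engel law and (4.2) bound the left-hand side by $CL_r\varepsilon\le\delta_r$.

Let $0\le j\le r-2$, and assume (4.3) for $j+2$. For $x\in B_{L_{j+2}}$, write $Z=Z_j(x)$ and $Y'=Z^{-1}YZ$. Then $Z_{j+1}(x)=(Y')^{-1}Y$. As all these matrices are unitary,
$$\|Z_{j+1}(x)-1\|=\|Y-Y'\|,\qquad \|Z_{j+2}(x)-1\|=\|YY'-Y'Y\|. \tag{4.4}$$

Put $\theta=\delta_{j+2}^{1/3}=\delta_{j+1}^{4/3}$. Join two eigenvalues of $Y$ when their distance is less than $\theta$, and call the resulting components clusters. There are at most $D$ clusters, each has diameter at most $D\theta$, and distinct clusters are at distance at least $\theta$.

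Let $E$ be the spectral projection of $Y$ for one cluster. Then $E'=Z^{-1}EZ$ is the corresponding projection of $Y'$. By (4.4), $\|YY'-Y'Y\|_2\le\sqrt D\,\theta^3$. Applying Lemma 2.1 first with $A=Y$ and then with $A=Y'$, we get
$$\|EE'-E'E\|_2\le\sqrt D\,\theta.$$
By Lemma 2.2, the integer $f(x)$ nearest to $\operatorname{tr}(EE')$ belongs to $[0,D]$ and satisfies
$$|f(x)-\operatorname{tr}(EE')|\le2D\theta^2. \tag{4.5}$$
This defines $f$ on $B_{L_{j+2}}=B_{4NL_{j+1}}$.

For $x,x'\in B_{2NL_{j+1}}$, put
$$M(x,x')=\operatorname{tr}(E\widetilde Z^{-1}E\widetilde Z),\qquad \widetilde Z=e_j(U(x)U(x'),Y).$$
The matrix $U(x)$ or its inverse occurs $2^{j+1}\le2^{r-1}$ times in this trace. Expanding in matrix entries expresses $M$ as a sum of at most $(d^2)^{2^{r-1}}\le N$ products of a function of $x$ and a function of $x'$. Thus $\operatorname{rank}M\le N$. By (4.1), (4.2) and (4.5),
$$|f(xx')-M(x,x')|\le2D\theta^2+CDL_r\varepsilon\le D^{-a}<(2ND)^{-2}.$$
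Proposition 2.6, with $K=\mathbb Q$, shows that $f$ is constant on $B_{L_{j+1}}$. Its value is $\operatorname{rank}E$, because $Z_j(1)=1$. For $x$ in this ball, (4.5) now gives
$$\|E-E'\|_2^2=2\operatorname{rank}E-2\operatorname{tr}(EE')\le4D\theta^2.$$

Choose a point $z_i$ in each cluster, and let $E_i$ be the projection for that cluster. Then $\|Y-\sum z_iE_i\|\le D\theta$, and the same bound holds for $Y'$ and the $E_i'$. For large $D$, it follows that
$$\|Y-Y'\|\le2D\theta+2D^{3/2}\theta\le D^2\delta_{j+1}^{4/3}\le\delta_{j+1}.$$
In view of (4.4), this is (4.3) for $j+1$, and the induction is complete.

Since $y\in S$ was arbitrary, (4.3) for $j=1$ says that the matrices $U(s)$, $s\in S$, commute up to an error $\delta_1$. Evaluate the word $v_s$ on these matrices. The result is within $C\varepsilon$ of $U(s)$ by (4.2). It is within $C\delta_1$ of $1$ because all exponent sums in $v_s$ are zero. Hence
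$$\|\pi(s)Q-Q\|\le2\varepsilon+\|U(s)-1\|\le C\delta_1\le D^{-2}.\qquad\square$$

**5. Proof of the entropy bound.** Let $s_1,s_2,\dots$ be independent with law $\mu$, and let $X_j=s_1\cdots s_j$. A *cocycle* for a unitary representation $\pi$ is a map $b$ from $G$ to the representation space such that $b(gh)=b(g)+\pi(g)b(h)$. Put
$$\alpha=\frac1{2\beta+4}.$$
The first lemma shows that the increments of a cocycle along the walk spread over polynomially many directions.

LEMMA 5.1. *For every unitary representation $\pi$ of $G$ and every cocycle $b$ with $\sum_s\mu(s)\|b(s)\|^2=1$, we have*
$$\kappa_j:=\sum_{s,s'}\mu(s)\mu(s')\,\mathbb E|\langle\pi(X_j)b(s'),b(s)\rangle|^2\le C(j+1)^{-\alpha},\qquad j\ge0.$$

PROOF. Define
$$A_0v=\sum_s\mu(s)\langle v,b(s)\rangle b(s),\qquad TA=\sum_s\mu(s)\pi(s)A\pi(s)^{-1},$$
and let $A_j=T^jA_0$. Each $A_j$ is a positive operator of finite rank and trace $1$, and $\kappa_j=\operatorname{tr}(A_jA_0)\le1$. We may therefore assume that $j$ is large.

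On the space of Hilbert–Schmidt operators, $T$ is self-adjoint with spectrum in $[0,1]$. As $\|A_0\|_2\le1$, the spectral theorem gives
$$\sum_s\mu(s)\|\pi(s)A_j-A_j\pi(s)\|_2^2=2\langle(1-T)A_j,A_j\rangle\le2\max_{0\le x\le1}(1-x)x^{2j}\le\frac1j. \tag{5.2}$$

Let $D=\lfloor c_1j^\alpha\rfloor$, where $c_1>0$ is a small constant. For large $j$ we have $D\ge D_0$. Fewer than $D$ eigenvalues of $A_j$, counted with multiplicity, exceed $1/D$. Hence $(1/D,2/D)$ contains an open interval of length $D^{-2}$ free of eigenvalues. Let $Q$ be the spectral projection of $A_j$ for the eigenvalues to the right of this interval. Then
$$\operatorname{rank}Q\le D,\qquad A_j\le Q+2/D.$$
By Lemma 2.1 and (5.2), if $c_1$ is small enough,
$$\|\pi(s)Q-Q\pi(s)\|_2\le CD^2j^{-1/2}\le D^{-\beta},\qquad s\in S.$$
Theorem 1.7 applies. Taking adjoints and telescoping, we get $\|Q\pi(g)-Q\|\le|g|D^{-2}$ for all $g\in G$.

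The cocycle identity now shows that, for $u_1,\dots,u_n\in S$,
$$\Bigl\|Qb(u_1\cdots u_n)-\sum_iQb(u_i)\Bigr\|\le Cn^2D^{-2}.$$
Apply this first to the words $ss^{-1}$ and then to the words $v_s$. Since the latter have zero exponent sums, $\|Qb(s)\|\le CD^{-2}$ for all $s\in S$. Therefore
$$\kappa_j\le\operatorname{tr}(QA_0)+\frac2D\le CD^{-4}+\frac2D\le Cj^{-\alpha}.\qquad\square$$

PROOF OF THEOREM 1.9. The quotient $H$ is infinite by Condition 1.6. Let $\pi$ be the representation of $G$ on $\ell^2(H)$ by left translations, and put
$$P=\sum_s\mu(s)\pi(s),\qquad \Delta=1-P,\qquad \lambda=\inf\operatorname{spec}\Delta.$$
Note that $0\le P\le1$, and that for all vectors $\eta,\xi$,
$$\sum_s\mu(s)\langle\pi(s)\eta-\eta,\ \pi(s)\xi-\xi\rangle=2\langle\Delta\eta,\xi\rangle. \tag{5.3}$$

Write $h_t=\operatorname{Ent}(p_{t+1})-\operatorname{Ent}(p_t)$ and $u_t=\sqrt{p_t}$. Since $p_{t+1}=Pp_t$, the number $h_t$ is the $\mu$-average of the relative entropies of $\pi(s)p_t$ with respect to $p_{t+1}$. Relative entropy dominates the squared $\ell^2$-distance between square roots. Thus
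$$h_t\ge\sum_s\mu(s)\|\pi(s)u_t-u_{t+1}\|^2\ge1-\|Pu_t\|^2\ge\langle\Delta u_t,u_t\rangle\ge\lambda. \tag{5.4}$$
The second inequality holds because the mean square distance is minimized at the mean $Pu_t$.

We claim that, for every integer $n\ge2$,
$$\lambda<n^{-2}\quad\Longrightarrow\quad\operatorname{Ent}(p_n)\ge cn^\alpha. \tag{5.5}$$
If $\lambda<n^{-2}$, choose $\xi\ne0$ in the spectral subspace of $\Delta$ for $[0,n^{-2}]$. As $H$ is infinite, $\xi$ is not invariant, and we may normalize it by $2\langle\Delta\xi,\xi\rangle=1$. The cocycle $b(g)=\pi(g)\xi-\xi$ then satisfies
$$\sum_s\mu(s)\|b(s)\|^2=1,\qquad \Bigl\|\sum_s\mu(s)b(s)\Bigr\|=\|\Delta\xi\|\le\frac1n. \tag{5.6}$$

The function $f_s(g)=\langle b(g),b(s)\rangle$ depends only on the image of $g$ in $H$. For $0\le t<n$, (5.3) gives
$$\sum_s\mu(s)\sum_{g\in H}f_s(g)\,(\pi(s)p_t-p_t)(g)=2\langle\Delta P^t\xi,\xi\rangle\ge(1-n^{-2})^t\ge\frac12.$$
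We have, pointwise on $H$,
$$\pi(s)p_t-p_t=(\pi(s)u_t-u_t)(\pi(s)u_t+u_t),\qquad (\pi(s)u_t+u_t)^2\le Cp_{t+1}.$$
The Schwarz inequality, together with (5.3) and (5.4), therefore yields
$$1\le Ch_t\sum_s\mu(s)\,\mathbb E|f_s(X_{t+1})|^2. \tag{5.7}$$

By the cocycle identity,
$$f_s(X_{t+1})=\sum_{j=0}^t\langle\pi(X_j)b(s_{j+1}),b(s)\rangle.$$
By (5.6), the conditional mean of the $j$th term given $s_1,\dots,s_j$ has modulus at most $\|b(s)\|/n$. After these means are subtracted, the terms are orthogonal and their second moments have not increased. Using Lemma 5.1, we obtain
$$\sum_s\mu(s)\,\mathbb E|f_s(X_{t+1})|^2\le2+2\sum_{j=0}^t\kappa_j\le Cn^{1-\alpha}.$$
By (5.7), $h_t\ge cn^{\alpha-1}$ for $0\le t<n$. Summing over $t$ proves (5.5).

Now let $t\ge8$ and $n=\lfloor t^{1/3}\rfloor$. If $\lambda\ge n^{-2}$, then (5.4) gives
$$\operatorname{Ent}(p_t)\ge t\lambda\ge t^{1/3}.$$
Otherwise, (5.5) gives
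$$\operatorname{Ent}(p_t)\ge\operatorname{Ent}(p_n)\ge ct^{\alpha/3}.$$
Finally, for $1\le t<8$ we have $\operatorname{Ent}(p_t)\ge\operatorname{Ent}(p_1)\ge c$, since $p_1$ has at least two atoms, each of mass at least $\min_{s\in S}\mu(s)$. As $\alpha/3=1/(6\beta+12)$, the proof is complete. □

**6. Proof of the growth bounds.** Let $F$ be the relatively free group on $k$ generators for the law $x^m=1$ or $e_r(x,y)=1$. Let $G$ be the intersection of its subgroups of finite index. The following reduction is a known consequence of (b) and (d). The finite generation argument goes back to Milnor [15] (cf. also [11]), and we include it for completeness.

LEMMA 6.1. *The group $G$ satisfies Condition* 1.6. *The quotient $F/G$ is finite in the bounded exponent case and nilpotent in the Engel case.*

PROOF. For exponent $m$, (b) shows that $G$ has finite index in $F$. It is therefore finitely generated and has no proper subgroup of finite index.

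In the Engel case, $F/G$ is nilpotent by (d), and hence polycyclic. To prove that $G$ is finitely generated, it suffices by induction to treat a normal subgroup $M$ of a finitely generated $r$-Engel group $F_1$ with $F_1/M$ cyclic. We may assume that this quotient is infinite. Choose generators $y,x_1,\dots,x_q$ of $F_1$ such that $x_i\in M$ and $y$ generates the quotient. Then $M$ is generated by the conjugates $y^{-n}x_iy^n$, $n\in\mathbb Z$.

Since $e_{j+1}=e_j^{-1}(y^{-1}e_jy)$, the word $e_r(x,y)$ is a product of the conjugates $y^{-n}xy^n$, $0\le n\le r$, and their inverses. Those with $n=0$ and $n=r$ each occur exactly once. Thus, among any $r+1$ consecutive conjugates, the first and the last each lie in the subgroup generated by the other $r$. It follows that $M$ is generated by the conjugates with $0\le n<r$.

Suppose now that $G$ has a nontrivial finite quotient. Being finitely generated, it then has a proper characteristic subgroup $G_1$ of finite index. The group $F/G_1$ is finitely generated and finite-by-nilpotent. It is therefore virtually nilpotent, and so residually finite. This contradicts the definition of $G$. □

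PROOF OF THEOREMS 1.2 AND 1.3. Write $\Gamma$ as a quotient of $F$ by means of its given generators, and let $H$ be the image of $G$. If $H$ were trivial, Lemma 6.1 would make $\Gamma$ finite or nilpotent, respectively. Hence $H$ is nontrivial.

Choose $S$ and $\mu$ for $G$, and let $J$ bound the lengths of the elements of $S$ in the generators of $F$. These choices depend only on $k$ and the law. For $n\ge J$, the measure $p_{\lfloor n/J\rfloor}$ is supported in the ball of radius $n$ in $\Gamma$. By Theorem 1.9,
$$\log V(n)\ge\operatorname{Ent}(p_{\lfloor n/J\rfloor})\ge cn^{1/(6\beta+12)}.$$
For $n<J$, the bound holds with a smaller constant because $V(n)\ge2$. It remains to note that $6\beta+12$ equals $60m+48\le100m$ in the first case and $30\cdot8^r+12\le8^{r+2}$ in the second. □

PROOF OF COROLLARY 1.4. For (i) we use the averaging argument of Coulhon and Saloff-Coste [4]. Every $g$ in the ball of radius $n$ satisfies $|gA\cap A|>|A|/2$. Since $\sum_g|gA\cap A|=|A|^2$, we get $V(n)\le2|A|$.

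For (ii) we use Varopoulos's theorem that the growth bound (1.1), with $0<\gamma\le1$, implies the upper bound $C\exp(-c'n^{\gamma/(\gamma+2)})$ for the return probability of simple random walk; see Corollary 14.5 of [20]. □
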